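\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Area and capacity of a billiard table]{The marked length spectrum of a convex billiard determines its area and its logarithmic capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
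We prove that the marked length spectrum of a smooth strictly convex planar billiard table determines its area and its logarithmic capacity. No symmetry, genericity or closeness to an ellipse is assumed, and only arbitrarily small rotation numbers are used. For analytic tables, the unmarked length spectrum or the Dirichlet spectrum is enough. The proof continues Lazutkin's caustics holomorphically to imaginary values of their parameter, although the boundary is only smooth. There they become the free boundaries of an obstacle problem, whose behavior at infinity is governed by the exterior Riemann map. As an application, we show that the members of an explicit family of non-elliptic ovals are spectrally determined.
\end{abstract}

\section{Introduction}

A \textit{table} is a compact convex set $\Omega\subset\RR^2=\CC$ whose boundary is $\mathscr C^\infty$-smooth and has positive curvature. A billiard trajectory in $\Omega$ moves along straight lines and is reflected elastically at the boundary. Periodic trajectories are the critical points of the perimeter among inscribed polygons, and their lengths form the \textit{length spectrum}.

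For $0<j/q\le 1/2$, let $L_{j/q}$ be the largest length of a periodic trajectory with $q$ reflections and winding number $j$. The map $j/q\mapsto L_{j/q}$ is the \textit{marked length spectrum}. The numbers $L_{j/q}/q$ extend to a continuous concave function $\beta_\Omega$ on $[0,1/2]$, which is Mather's $\beta$-function with the sign reversed.

\subsection{Main results}
The rigidity theorems of De Simoi, Kaloshin and Wei \cite{DKW} for these billiards, and of Fierobe, Sorrentino and Vig \cite{FSV} for symplectic billiards, concern symmetric tables close to a disk or to an ellipse. Much less is known about an arbitrary table. The function $\beta_\Omega$ determines the perimeter and the Marvizi--Melrose invariants, but these are boundary integrals of local expressions in the curvature. To our knowledge, even the following was open.

\medskip
\textbf{Question.} \textit{Does the marked length spectrum determine the area of a table? Which other global features of the table does it determine?}
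\medskip

The \textit{logarithmic capacity} of $\Omega$ is the number $\kappa>0$ for which there is a conformal map $\Phi(\xi)=\kappa\xi+O(1)$ from $\{|\xi|>1\}$ onto $\CC\setminus\Omega$.

\begin{theorem}[Smooth tables]\label{thm:smooth}
If two tables have the same marked length spectrum for all sufficiently small rotation numbers, then they have the same area and the same logarithmic capacity. It is enough that their $\beta$-functions agree on a set of positive upper density at $0$.
\end{theorem}

\begin{theorem}[Analytic tables]\label{thm:analytic}
If two tables with real analytic boundaries have the same length spectrum, or the same Dirichlet spectrum, then they have the same area and the same logarithmic capacity.
\end{theorem}

The Dirichlet spectrum gives the area by Weyl's law. That it also gives the capacity, a nonlocal quantity defined by the \textit{exterior} of the drum, is new.

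\begin{corollary}[Deformations]\label{cor:deformation}
The area and the capacity are constant along every continuous family of tables with constant length spectrum, and along every $\mathscr C^1$ family of tables with constant Dirichlet or Neumann spectrum.
\end{corollary}

The two invariants can identify tables which are far from the disk. For $0\le a<a_*=(2\sqrt{13}-7)/3$, the curve
\[
\xi\longmapsto \xi+\frac{8a\xi}{\xi^2+a},\qquad |\xi|=1,
\]
bounds an analytic table $\mathcal O_a$, which is not an ellipse if $a>0$. As $a\to a_*$, it tends to an oval with two flat points, almost four times as long as it is wide.

\begin{theorem}[Spectrally determined ovals]\label{thm:ovals}
Up to isometry, $\mathcal O_a$ is determined among all tables by its marked length spectrum near rotation number $0$. Among analytic tables, it is determined by its length spectrum, and also by its Dirichlet spectrum.
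\end{theorem}

These results come from one structural statement, Theorem \ref{thm:main} below. The length of a caustic, viewed as a function of its Lazutkin parameter, is defined only on a Cantor set. We show that it is the boundary value of a holomorphic function, and we compute this function along the whole imaginary axis by solving an obstacle problem. The area and the capacity are the first two coefficients of its expansion at infinity. In particular, the part of the marked length spectrum carried by Lazutkin's caustics is \textit{equivalent} to one explicit function defined by an elliptic problem.

\begin{remark}
We do not prove that an arbitrary table is spectrally rigid. The method is also tied to the elastic reflection law, for which a reflection with a complex angle can take place at a real point of the boundary. We do not know an analogue for smooth symplectic billiards.
\end{remark}

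\subsection{Background}
Marvizi and Melrose \cite{MM} introduced their invariants through the asymptotics of $L_{1/q}$. Siburg \cite{Siburg} related these invariants, and the caustics, to $\beta$. Buhovsky and Kaloshin \cite{BK} showed that the invariants do not determine a smooth table. The marked length spectrum determines Lyapunov exponents of maximizing periodic orbits of generic tables \cite{HKS}, and marked isospectral sets are compact \cite{Vig}. Popov \cite{Popov} and Popov and Topalov \cite{PT} proved that the actions of KAM curves are preserved by isospectral deformations. When the lengths of \textit{all} periodic orbits are preserved, constancy of the area is suggested by the volume property of embedded contact homology \cite{CGHR}, which involves the whole phase space.

Deformational rigidity near ellipses is known under symmetry assumptions \cite{DKW,FSV,FKS}. Nearly circular ellipses are determined by their Laplace spectrum \cite{HZ}. Other determined domains were found as extremals of local invariants \cite{MM,Watanabe}; Theorem \ref{thm:ovals} applies this idea to a nonlocal invariant. The curves $\partial\mathcal O_a$ were discovered by Crowdy \cite{Crowdy} as equilibrium shapes of bubbles. See \cite{Niebel} for the associated variational problem.

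The closest earlier work concerns complex rotation numbers in the \textit{analytic} category. Carminati, Marmi, Sauzin and Sorrentino \cite{CMSS} extended $\beta$ to the complex domain for standard-like maps; see also \cite{Helfter}. Fierobe, Kaloshin and Trujillo \cite{FKT} did so near $0$ for analytic billiards. They deduced that $\beta$ is determined on the KAM set by its values on a subset of positive measure. Theorem \ref{thm:main} gives a quasianalyticity property of this kind for $\mathscr C^\infty$ tables, together with a global continuation. Our way of avoiding analyticity, by gluing the two sides of a complex ring, is inspired by the complex rotation numbers of circle diffeomorphisms, which go back to Arnold \cite{BG}.

\subsection{Outline of the paper}
Section \ref{sec:def} recalls what we need about caustics, introduces the obstacle problem and states Theorem \ref{thm:main}. Section \ref{sec:construction} constructs the holomorphic continuation and proves the theorems. Appendix \ref{app:formal} treats formal caustics and analytic tables. Appendix \ref{app:linear} inverts the linearized equation. Appendix \ref{app:infinity} computes the expansion at infinity, and Appendix \ref{app:ovals} proves the sharp inequality behind Theorem \ref{thm:ovals}.

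\section{Definitions and statements}\label{sec:def}

We write $\TT=\RR/2\pi\ZZ$, and $\ell$, $A$, $\kappa$ for the perimeter, area and capacity of $\Omega$. Constants may depend on the tables under consideration.

\subsection{Billiard map and caustics}
We use the coordinates of Bialy and Mironov \cite{BM}. Let $e(x)=(\cos x,\sin x)$, let $h(x)$ be the support function of $\Omega$, and let $\rho=h+h''>0$ be the radius of curvature. The boundary point with outer normal $e(x)$ is $z(x)=he+h'e'$, and $z'=\rho e'$. The pair $(\varphi,p)$ denotes the line $\langle z,e(\varphi)\rangle=p$, oriented by $e'(\varphi)$. A reflection at $z(x)$, making an angle $\delta$ with the boundary, sends $(x-\delta,p_-)$ to $(x+\delta,p_+)$, where
\[
p_\pm(x,\delta)=\langle z(x),e(x\pm\delta)\rangle=h(x)\cos\delta\pm h'(x)\sin\delta .
\]
Thus a convex curve with support function $p$ is a caustic when there is a function $\delta(x)$ such that
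\begin{equation}\label{eq:caustic}
p(x\pm\delta(x))=p_\pm(x,\delta(x)).
\end{equation}
The graph of $\delta$ is then an invariant curve of the billiard map. Differentiation shows that \eqref{eq:caustic} is equivalent to
\begin{equation}\label{eq:string}
p(x+\delta)+p(x-\delta)=2h\cos\delta,\qquad 2h\sin\delta-\int_{x-\delta}^{x+\delta}p=Q,
\end{equation}
with $Q$ constant. The number $Q$ is the \textit{Lazutkin parameter} of the caustic, and $c=\int_\TT p$ is its length. If the rotation number $\omega$ is irrational, then $\beta$ is differentiable at $\omega$ and
\begin{equation}\label{eq:legendre}
c=\beta'(\omega),\qquad Q=\beta(\omega)-\omega\beta'(\omega);
\end{equation}
see \cite[Section 3.2]{Siburg}.

\subsection{Lazutkin's caustics}
We use Lazutkin's theorem \cite{Lazutkin} in the following form. The smoothness of the family up to the boundary comes from the normal form of \cite[Section 2]{Popov}, which builds on \cite{KP}.

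\begin{theorem}\label{thm:KAM}
There are $t_0>0$, a closed set $E\subset[0,t_0]$ with no isolated points and with density one at $0$, and a $\mathscr C^\infty$ function $\delta(x,t)$ on $\TT\times[0,t_0]$ with $\delta(x,0)=0$ and $\partial_t\delta(x,0)>0$, such that for $t\in E\setminus\{0\}$ the graph of $\delta(\cdot,t)$ is an invariant curve with irrational rotation number.
\end{theorem}

We decrease $t_0$ whenever necessary. Define $p(\cdot,t)$ by the equation with the plus sign in \eqref{eq:caustic}. For $t\in E$, the other equation holds by invariance.

If $\delta=ta(x)+O(t^2)$, then $p=h-\frac12\rho a^2t^2+O(t^3)$, and the left side of the second equation in \eqref{eq:string} is $\frac23\rho a^3t^3+O(t^4)$. After a smooth change of $t$, we may assume that its mean over $x$ is exactly $\frac23t^3$. Thus \eqref{eq:string} holds for $t\in E$ with
\[
Q(t)=\tfrac23t^3 .
\]
Since $E$ accumulates at $0$, the Taylor series of $(\delta,p)$ in $t$ solves \eqref{eq:string} formally. By Lemma \ref{lem:formal}, $a=\rho^{-1/3}$, and $\delta$ and $p$ extend to smooth functions which are respectively odd and even in $t$. Put
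\[
c(t)=\int_\TT p(\varphi,t)\,d\varphi=\ell-\frac{t^2}{2}\int_\TT\rho^{1/3}+O(t^4),\qquad
\omega(t)=-\frac{Q'(t)}{c'(t)} .
\]
Then $\omega$ is a smooth diffeomorphism near $0$, and $\omega(0)=0$.

For $t\in E\setminus\{0\}$, the rotation number $\omega_t$ of the caustic equals $\omega(t)$. Indeed, by \eqref{eq:legendre} and concavity of $\beta$, the function $t'\mapsto Q(t')+c(t')\omega_t$ attains its minimum over $E\setminus\{0\}$ at $t$. This proves the claim at two-sided accumulation points of $E$, and hence everywhere by continuity. The set $\Xi=\omega(E)$ has density one at $0$.

The Taylor coefficients of $c(t)$ are, up to normalization, the \textit{Marvizi--Melrose invariants}. They carry the same information as the asymptotic expansion of $L_{1/q}$ in powers of $q^{-2}$; see \cite{MM} and \cite[Section 3.2]{Siburg}.

\subsection{The flux function}
For $\tau>0$, consider the obstacle problem on the half-cylinder $\TT\times[0,\infty)$:
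\begin{equation}\label{eq:obstacle}
W\ge0,\qquad \Delta W=\rho(x)\sinh y\cdot\mathbf 1_{\{W>0\}},\qquad W(x,0)=\tau .
\end{equation}
It has a unique $\mathscr C^1$ solution with compact support. Existence and regularity are classical \cite[Chapter 1]{Friedman}: one minimizes $\iint(\frac12|\nabla W|^2+\rho\sinh y\,W)$, and one bounds the support by comparison with a solution independent of $x$. Uniqueness follows from the maximum principle. We define the \textit{flux function} of $\Omega$ by
\[
F_\Omega(\tau)=\ell-\int_\TT W_y(x,0)\,dx=\ell+\iint_{\{W>0\}}\rho(x)\sinh y\,dx\,dy .
\]

\begin{theorem}\label{thm:main}
For two tables $\Omega_1$ and $\Omega_2$, the following are equivalent:
\begin{enumerate}
\item $\beta_{\Omega_1}=\beta_{\Omega_2}$ on a set of positive upper density at $0$;
\item $\beta_{\Omega_1}=\beta_{\Omega_2}$ on a set of density one at $0$;
\item $F_{\Omega_1}=F_{\Omega_2}$ on $(0,\infty)$.
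\end{enumerate}
Moreover, there is $\omega_0>0$ such that these conditions hold as soon as the two $\beta$-functions agree on a subset of $\Xi_1\cap\Xi_2\cap(0,\omega_0)$ of positive measure.
\end{theorem}

\begin{proposition}\label{prop:infinity}
Let $\gamma=F_\Omega(\tau)/2\pi$. As $\tau\to\infty$, we have $\gamma\to\infty$ and
\[
\tau=\gamma\log\frac{2\gamma}{\kappa}-\gamma+\frac{A}{4\pi\gamma}+O(\gamma^{-2}).
\]
In particular, $F_\Omega$ determines $\kappa$ and $A$.
\end{proposition}

Proposition \ref{prop:infinity} is proved in Appendix \ref{app:infinity}.

\begin{remark}
For the disk of radius $R$, the caustics satisfy $c=2\pi R\cos\delta$ and $Q=2R(\sin\delta-\delta\cos\delta)$. The obstacle problem gives $F=2\pi R\cosh d$ and $\tau=R(d\cosh d-\sinh d)$. The two are related by $\delta=id$ and $Q=-2i\tau$. We shall see that this relation holds for every table.
\end{remark}

\section{Construction of a holomorphic continuation}\label{sec:construction}

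\subsection{Complex caustics}
Equation \eqref{eq:caustic} evaluates $h$ only at the real point $x$. It therefore makes sense for complex $\delta$, provided that $p$ is holomorphic on the ring swept out by the segments from $x-\delta(x)$ to $x+\delta(x)$. We pull $p$ back to the fixed cylinder $\Sigma=\TT\times[-1,1]$.

Fix $\alpha=1/2$. A \textit{configuration} is a pair $u=(\delta,P)$ of complex functions $\delta\in\mathscr C^{1,\alpha}(\TT)$ and $P\in\mathscr C^{1,\alpha}(\Sigma)$ such that
\[
P(x,\pm1)=p_\pm(x,\delta(x)).
\]
We identify $u$ with $(\delta,P-h\cos\delta-yh'\sin\delta)$. The second component vanishes on $\partial\Sigma$, so configurations form a Banach space. With $\varphi=x+y\delta(x)$, set
\begin{gather*}
\J(u)=P_x\varphi_y-P_y\varphi_x,\qquad c(u)=\frac12\iint_\Sigma P\varphi_x,\\
Q(u)=\frac1{2\pi}\int_\TT\Big(2h\sin\delta-\delta\int_{-1}^1P\,dy\Big)dx .
\end{gather*}
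By Stokes' formula, $\iint\J(u)=-\int_\TT(2h\sin\delta)'=0$. Hence $\G=(\J,Q)$ takes values in $\mathscr C^\alpha_0(\Sigma)\times\CC$, where the subscript means zero mean. The maps $\G$ and $c$ are holomorphic, and their derivatives are bounded on bounded sets.

We call $u$ a \textit{complex caustic} if $\J(u)=0$. We call $u$ \textit{$(M,\lambda)$-regular} if
\[
\|\delta\|_{\mathscr C^3}+\|P\|_{\mathscr C^3}\le M,\qquad |\varphi_x|\ge 1/M,\qquad \im\mu\ge\lambda>0,
\]
where $\mu=\varphi_y/\varphi_x$. Taking $y=0$ then gives $\im\delta\ge\lambda$. Finally, $u$ is \textit{symmetric} if it is fixed by the isometric involution
\[
(\delta,P(x,y))\longmapsto(-\bar\delta,\overline{P(x,-y)}).
\]
This involution preserves complex caustics and changes $Q$ into $-\bar Q$.

The next proposition, proved in Appendix \ref{app:linear}, says that approximate complex caustics can be corrected, with a loss which is only polynomial in $\lambda$.

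\begin{proposition}\label{prop:correction}
For every $M$ there are $m\ge1$ and $\lambda_0\in(0,1/4)$ with the following property. Let $u_0$ be $(M,\lambda)$-regular with $\lambda\le\lambda_0$, let $Q_0\in\CC$, and suppose that
\[
\eta:=\|\J(u_0)\|_{\mathscr C^2}+|Q(u_0)-Q_0|\le\lambda^{4m}.
\]
Then there is exactly one complex caustic $u$ with $Q(u)=Q_0$ and $\|u-u_0\|\le\lambda^{2m}$. It satisfies $\|u-u_0\|\le\eta^{2/3}$, and $D\G(u)$ is invertible.
\end{proposition}

We shall use two consequences of the uniqueness.
\begin{enumerate}
\item[(H)] If $u_0$ and $\lambda$ depend continuously on a complex parameter, and $Q_0$ depends on it holomorphically, then $u$ depends on it holomorphically. Indeed, $u$ lies in the interior of the ball of uniqueness, so it is locally the image of $(0,Q_0)$ under a holomorphic local inverse of $\G$.
\item[(S)] If $u_0$ is symmetric and $Q_0\in i\RR$, then $u$ is symmetric, and its first component has positive imaginary part.
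\end{enumerate}

\subsection{Imaginary caustics and the obstacle problem}
Put $U(x,y)=h(x)\sinh y$, so that $\Delta U=\rho\sinh y$, and let $M_0=1+\max|\rho'|/\rho$.

\begin{proposition}\label{prop:obstacle}
Let $\tau>0$.
\begin{enumerate}
\item The solution of \eqref{eq:obstacle} satisfies $\{W>0\}=\{y<d(x)\}$, where $d$ is smooth and positive and $|d'|\le M_0$. In particular, $F_\Omega(\tau)=\int_\TT\rho\cosh d$.
\item There is a smooth symmetric complex caustic with $\delta=id$ and $Q=-2i\tau$.
\item Every symmetric complex caustic $u$ with $\im\delta>0$ and $Q(u)=-2i\tau$ satisfies $c(u)=F_\Omega(\tau)$.
\end{enumerate}
Consequently, $F_\Omega$ is real analytic on $(0,\infty)$.
\end{proposition}

\begin{proof}
(1) The function $W$ is subharmonic, so $W\le\tau$ and $W_y(x,0)\le0$. In $\{W>0\}$, the functions $Z_\pm=M_0W_y\pm W_x$ satisfy
\[
\Delta Z_\pm=M_0\rho\cosh y\pm\rho'\sinh y>0 .
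\]
They vanish on the free boundary and are nonpositive on $y=0$. Hence $Z_\pm\le0$, and $\{W=0\}$ is the epigraph of a positive $M_0$-Lipschitz function $d$.

The contact set therefore has positive density at each free boundary point, and the right side of the equation is smooth and positive there. Under these conditions the free boundary is $\mathscr C^\infty$, and $W$ is smooth up to it, by the theorems of Caffarelli \cite{Caffarelli} and Kinderlehrer and Nirenberg \cite{KN}. The formula for $F_\Omega$ follows from $\int\rho=\ell$.

(2) The function $w=U+\tau-W$ is harmonic in $\{0<y<d(x)\}$ and vanishes on $y=0$. Extend it as an odd function of $y$. Then $p=w_y+iw_x$ is a holomorphic function of $x+iy$ in $\{|y|<d(x)\}$. Since $\nabla W=0$ on $y=d$,
\[
p(x\pm id)=h\cosh d\pm ih'\sinh d=p_\pm(x,id).
\]
So $\delta=id$ and $P=p\circ\varphi$ define a symmetric complex caustic. Moreover,
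\[
2h\sin(id)-\int_{x-id}^{x+id}p=2i(U-w)(x,d(x))=-2i\tau .
\]

(3) Write $\delta=id$, with $d>0$. Then $\varphi$ is a diffeomorphism from $\Sigma$ onto $\{|y|\le d(x)\}$. The equation $\J=0$ says that $p=P\circ\varphi^{-1}$ is holomorphic, and symmetry gives $p(\bar\varphi)=\overline{p(\varphi)}$.

Let $w(x,y)=\int_0^y\re p(x+iy')\,dy'$. Then $w$ is harmonic and $p=w_y+iw_x$. The boundary condition says that $\nabla w=\nabla U$ on $y=d$. So $U-w$ is constant on this curve, and the constant is $-\tau$ because $Q(u)=-2i\tau$.

The function $W=U+\tau-w$ thus vanishes with its gradient on $y=d$. It equals $\tau$ on $y=0$ and solves $\Delta W=\rho\sinh y$. Its derivative $W_y=h\cosh y-\re p$ is strictly subharmonic in $\{|y|<d\}$ and vanishes on the boundary, so it is negative. Hence $W>0$ for $0\le y<d$, and the extension of $W$ by zero solves \eqref{eq:obstacle}. By Cauchy's theorem,
\[
c(u)=\int_\TT p\,dx=\int_\TT\big(h-W_y(x,0)\big)\,dx=F_\Omega(\tau).
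\]

Finally, the caustic in (2) has $\im\mu=d/(1+y^2d'^2)>0$, so it is $(M,\lambda)$-regular for some $M$ and all small $\lambda$. Apply Proposition \ref{prop:correction} to it, with $Q_0=-2i\tau'$ and $\tau'\in\CC$ near $\tau$. By (H), $c(u)$ is holomorphic in $\tau'$. By (S) and (3), it equals $F_\Omega(\tau')$ for real $\tau'$.
\end{proof}

\subsection{Continuation of Lazutkin's caustics}
For a closed set $E\ni0$ and $\eps_1>0$, let
\[
\D(E,\eps_1)=\{\eps\in\CC:\ |\re\eps|<\eps_1,\ \ \dist(\re\eps,E)<\im\eps<2\eps_1\}.
\]
This is a Jordan domain with rectifiable boundary. It contains the segment from $0$ to $2i\eps_1$, without its endpoints, and its boundary contains $E\cap[0,\eps_1)$.

\begin{proposition}\label{prop:continuation}
Let $E$ be as in Theorem \ref{thm:KAM}. For small $\eps_1$, there is a bounded holomorphic function $C_\Omega$ on $\D(E,\eps_1)$ such that
\[
\lim_{\eps\to t}C_\Omega(\eps)=c(t)\quad\text{for } t\in E\cap[0,\eps_1),
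\]
and $C_\Omega(is)=F_\Omega(s^3/3)$ for $0<s<2\eps_1$.
\end{proposition}

\begin{proof}
Extend $\delta(x,t)$ and $p(\varphi,t)$ smoothly to complex values $\eps$ of $t$ and to complex $\varphi$, in such a way that their $\bar\partial$-derivatives vanish to infinite order at real arguments. This is done by summing the Taylor series in the imaginary directions with even cutoff functions, as in Borel's lemma. Since $\delta$ is odd and $p$ is even in $t$, the extensions satisfy $\delta(x,is)\in i\RR$ and $p(\bar\varphi,is)=\overline{p(\varphi,is)}$ for real $s$.

Define a configuration $u_0(\eps)=(\delta,P)$ by $\delta=\delta(\cdot,\eps)$ and
\begin{equation}\label{eq:approx}
\begin{gathered}
P=p(x+y\delta,\eps)-\frac{1+y}2\,e_+-\frac{1-y}2\,e_-,\\
e_\pm=p(x\pm\delta,\eps)-p_\pm(x,\delta).
\end{gathered}
\end{equation}
It is symmetric when $\eps$ is imaginary.

We first check regularity. The function $\delta$ is real for real $\eps$, and $\delta=\eps\rho^{-1/3}+O(|\eps|^2)$. Hence $\im\delta=(\rho^{-1/3}+O(|\eps|))\im\eps$ and $\im\delta'=O(\im\eps)$. For small $\eps$ in the upper half-plane, we obtain
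\begin{equation}\label{eq:elliptic}
\im\mu=\frac{\im\delta+y\im(\delta\bar\delta')}{|1+y\delta'|^2}\ge b_0\im\eps
\end{equation}
with a constant $b_0>0$. So $u_0(\eps)$ is $(M,b_0\im\eps)$-regular, with $M$ fixed.

Next we estimate the error. The functions $\J(u_0(\eps))$ and $Q(u_0(\eps))-\frac23\eps^3$ are smooth in all variables. They vanish for $\eps\in E$. As $E$ has no isolated points, all their derivatives in $\re\eps$ vanish on $E$. Their derivatives in $\bar\eps$ vanish to infinite order on the real axis, because $\G$ is holomorphic and $\im\delta=O(\im\eps)$. They are therefore flat on $E$. Thus, with $Q_0=\frac23\eps^3$,
\[
\eta\le C_N\dist(\eps,E)^N\qquad\text{for every }N.
\]

On $\D(E,\eps_1)$ we have $\dist(\eps,E)\le2\im\eps$. If $\eps_1$ is small, Proposition \ref{prop:correction} applies throughout this domain and gives complex caustics $u(\eps)$. By (H), $C_\Omega(\eps)=c(u(\eps))$ is holomorphic. It differs from $c(u_0(\eps))$ by $O(\eta^{2/3})$, and $c(u_0(t))=c(t)$ for $t\in E$. This gives boundedness and the boundary values. For $\eps=is$ we have $Q_0=-2is^3/3$, and the last assertion follows from (S) and Proposition \ref{prop:obstacle}(3).
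\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Indices $1$ and $2$ refer to the two tables. Let $E=E_1\cap E_2$. For small $\eps_1$, both $C_{\Omega_1}$ and $C_{\Omega_2}$ are defined on $\D=\D(E,\eps_1)$. Put $\omega_0=\omega_1(\eps_1)$.

Suppose that $\beta_1=\beta_2$ on a set $Z\subset\Xi_1\cap\Xi_2\cap(0,\omega_0)$ of positive measure. This is the case under (1), because $\Xi_1$ and $\Xi_2$ have density one at $0$. At each non-isolated point $\omega$ of $Z$, we also have $\beta_1'(\omega)=\beta_2'(\omega)$. By \eqref{eq:legendre}, the two caustics of rotation number $\omega$ have the same Lazutkin parameter and the same length. So they correspond to the same $t\in E$, and $c_1(t)=c_2(t)$. These $t$ form a subset of $(0,\eps_1)$ of positive measure.

By the theorem of F. and M. Riesz, a bounded holomorphic function on a Jordan domain with rectifiable boundary vanishes identically if it tends to zero on a boundary set of positive length \cite[Chapter 6]{Pommerenke}. Hence $C_{\Omega_1}=C_{\Omega_2}$. It follows that $F_{\Omega_1}=F_{\Omega_2}$ near $0$, and then on $(0,\infty)$ by analyticity. This proves that (1) implies (3), as well as the last assertion.

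Assume (3). Then $C_{\Omega_1}=C_{\Omega_2}$ on a segment, and so on $\D$. Hence $c_1=c_2$ on $E\cap[0,\eps_1)$. At each non-isolated point $t>0$ of this set we get $c_1'(t)=c_2'(t)$, and so $\omega_1(t)=\omega_2(t)$. By \eqref{eq:legendre}, $\beta_1=\beta_2$ at this rotation number. These rotation numbers have density one at $0$, which is (2). Finally, (2) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Combine Theorem \ref{thm:main} with Proposition \ref{prop:infinity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
In an analytic table, the periodic trajectories with a given number of reflections have finitely many lengths, since these are the critical values of an analytic function on a relatively compact semianalytic set. In any table, periodic trajectories of bounded length with many reflections are nearly glancing, and their lengths are close to $\ell$ times their winding number.

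So $\ell$ is the smallest accumulation point of the length spectrum, and all lengths slightly below $\ell$ come from winding number one. The latter is the non-coincidence condition of Marvizi and Melrose. Among tables satisfying it, their invariants are determined by the lengths near $\ell$, and also by the Dirichlet spectrum \cite[Sections 5 and 7]{MM}.

Hence $c_1(t)$ and $c_2(t)$ have the same Taylor series. Proposition \ref{prop:analytic} gives $F_{\Omega_1}=F_{\Omega_2}$, and we conclude by Proposition \ref{prop:infinity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deformation}]
The length spectrum has measure zero by Sard's theorem, and each $L_{j/q}$ depends continuously on the table. So $\beta$ is constant along a family with constant length spectrum. Along a $\mathscr C^1$ Laplace isospectral family, Popov and Topalov \cite{PT} proved that $\beta(\omega)$ is constant for all $\omega$ in a set of density one at $0$. In both cases Theorem \ref{thm:smooth} applies.
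\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ovals}]
A table with the same spectral data as $\mathcal O_a$ has the same perimeter. By Theorem \ref{thm:smooth} or Theorem \ref{thm:analytic}, it also has the same area and capacity. It therefore realizes equality in Proposition \ref{prop:ovals}, and so it is similar to $\mathcal O_a$. The ratio of similarity is $1$, because the capacities agree.
\end{proof}

\appendix

\section{Formal caustics and analytic tables}\label{app:formal}

Substitute $\delta=\eps a(x)$, $p=h+\eps^2r$ and $Q=\frac23\eps^3$ in \eqref{eq:string}. Divide the two equations by $2\eps^2$ and $\eps^3$. With $v=(a,r)$, they become
\begin{equation}\label{eq:fixed}
\Psi(v):=\Big(\tfrac12\rho a^2+r,\ -\tfrac13\rho a^3-2ar-\tfrac23\Big)=R(\eps,v),
\end{equation}
where
\begin{align*}
R_1&=\eps^2g_1(x,a,\eps)-\tfrac12\big(r(x+\eps a)+r(x-\eps a)-2r(x)\big),\\
R_2&=\eps^2g_2(x,a,\eps)+\frac1\eps\int_{-\eps a}^{\eps a}\big(r(x+y)-r(x)\big)\,dy .
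\end{align*}
The functions $g_j$ are smooth and even in $\eps$, and they are analytic if $h$ is.

\begin{lemma}\label{lem:formal}
Equation \eqref{eq:fixed} has a unique formal power series solution with $a>0$ at $\eps=0$. It is even in $\eps$, and its constant term is $v_0=(\rho^{-1/3},-\frac12\rho^{1/3})$.
\end{lemma}

\begin{proof}
The only zero of $\Psi$ with $a>0$ is $v_0$, and $\det D\Psi(v_0)=-2\rho^{1/3}\neq0$. The map $R$ is even in $\eps$ and is $O(\eps^2)$. If two series agree modulo $\eps^k$, then their images under $R$ agree modulo $\eps^{k+2}$. Hence the iterates
\begin{equation}\label{eq:iteration}
v_{j+1}=\Psi^{-1}(R(\eps,v_j))
\end{equation}
are even, and $v_j$ agrees with the unique formal solution modulo $\eps^{2j+2}$.
\end{proof}

The next proof stops this iteration after about $1/|\eps|$ steps. This is Neishtadt's method; see \cite{MRT} for its use in billiards.

\begin{proposition}\label{prop:analytic}
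If two analytic tables have the same Taylor series of $c(t)$, then they have the same flux function.
\end{proposition}

\begin{proof}
Choose $\sigma>0$ such that, for each table, $h$ and $v_0$ are holomorphic and bounded in $|\im x|<2\sigma$. For $|\im x|<\sigma$, the map $\Psi$ has a holomorphic inverse on a fixed ball about $0$, with values near $v_0(x)$.

Let $b>0$ be small and $N\ge1$. We claim that for $j\le N+1$, the iterate $v_j$ of \eqref{eq:iteration} is holomorphic in
\[
|\im x|<\sigma\Big(1-\frac{j}{4N}\Big),\qquad|\eps|<\frac bN,
\]
and satisfies $|v_j-v_0|\le Cb^2$ there. Suppose that this holds for $j$, and let $x$ lie in the next strip. Then $R$ evaluates $r_j$ only at points at distance at least $\sigma/8N$ from the edge of its strip. At such points $|r_j''|\le CN^2$. So $|R|\le C|\eps|^2N^2\le Cb^2$, which proves the claim for $j+1$. The constants do not depend on $j$, $N$ or $b$, because $v_j$ stays in a fixed bounded set.

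The residual $\Psi(v_N)-R(\eps,v_N)$ is bounded for $|\im x|<\sigma/2$ and $|\eps|<b/N$, and it vanishes to order $2N$ at $\eps=0$. By the Schwarz lemma it is $O(4^{-N})$ for $|\eps|\le b/2N$. For the same reason, the integrals $\int_\TT(h+\eps^2r_N)$ of the two tables differ by $O(4^{-N})$ on this disk.

Define $u_0(\eps)$ by \eqref{eq:approx}, with $\delta=\eps a_N$ and $p=h+\eps^2r_N$. Equations \eqref{eq:string} hold up to $O(4^{-N})$ in a fixed strip. Differentiating the second one and using Cauchy's estimates, we get $\|e_\pm\|_{\mathscr C^3}=O(4^{-N})$. Since $p$ is holomorphic, it follows that $\eta=O(4^{-N})$ for $Q_0=\frac23\eps^3$, and that $c(u_0)=\int_\TT p+O(4^{-N})$.

The function $v_N$ is even in $\eps$ and real for real arguments, so $u_0$ is symmetric for imaginary $\eps$. Cauchy's estimates also give $\partial_\eps\delta=\rho^{-1/3}+O(b^2)$ and $\partial_\eps\delta'=O(1)$ for $|\eps|\le b/2N$. So \eqref{eq:elliptic} holds. For large $N$, Proposition \ref{prop:correction} therefore applies on
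\[
\mathcal U_N=\{b/4N<|\eps|<b/2N,\ \ \im\eps>|\eps|^2\}.
\]

By (H), (S) and Proposition \ref{prop:obstacle}(3), the function
\[
f(is)=F_{\Omega_1}(s^3/3)-F_{\Omega_2}(s^3/3)
\]
extends holomorphically to $\mathcal U_N$, where it is $O(4^{-2N/3})$. Nonempty intersections of the sets $\mathcal U_N$ are connected and meet the imaginary axis, so the extensions agree. Thus $f$ is holomorphic in a small disk tangent to $\RR$ at $0$, and $|f|\le Ce^{-b'/|\eps|}$ there for some $b'>0$.

In the variable $\zeta=-1/\eps$, the function $f$ is holomorphic in a half-plane and bounded by $Ce^{-b'|\zeta|}$. Such a function vanishes identically. We conclude by analyticity of the flux functions.
\end{proof}

\section{Estimates of the linearized equation}\label{app:linear}

Let $\mathcal V=\{v\in\mathscr C^{1,\alpha}(\Sigma):v(x,1)=v(x,-1)\}$. We regard its elements as continuous functions on the torus obtained by gluing the two boundary circles of $\Sigma$ along a \textit{seam}.

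\begin{lemma}\label{lem:linear}
Let $\|\mu\|_{\mathscr C^2(\Sigma)}\le M'$ and $\im\mu\ge\lambda$, with $0<\lambda\le1/2$. Then
\[
\Lambda v=\Big((\mu v)_x-v_y,\ \iint_\Sigma\mu v\Big)
\]
is an isomorphism from $\mathcal V$ onto $\mathscr C^\alpha_0(\Sigma)\times\CC$. Its inverse has norm at most $C\lambda^{-m_0}$, where $C$ and $m_0$ depend only on $M'$.
\end{lemma}

\begin{proof}
Let $\Lambda v=(f,q)$ and $K=\|f\|_{\mathscr C^\alpha}+|q|$. Fourier series on the torus give functions $v_0,w_0$, with $L^2$ norms at most $CK$, such that $\partial_xw_0-\partial_yv_0=f$ and $\iint w_0=q$. The functions $V=v-v_0$ and $Z=\mu v-w_0$ satisfy $Z_x=V_y$ on the torus, and $\iint Z=0$. So $\widehat Z\,\overline{\widehat V}$ is real for every Fourier mode, and $\im\iint Z\bar V=0$. Expanding this identity gives $\lambda\|v\|_2^2\le CK(\|v\|_2+K)$. Hence
\begin{equation}\label{eq:L2}
\|v\|_2\le CK/\lambda .
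\end{equation}

Next, let $g\in\mathcal V$ be supported in a small ball of radius $r$. Let $\mu_0$ be the value of $\mu$ at the center. If the center is on the seam, let $\mu_0$ take the two one-sided values, and measure $y$ from the seam. The coordinate $\zeta=x+\mu_0y$ is continuous and is linear on each side of the seam. This change of variables and its inverse have Lipschitz constants at most $C/\lambda$, and
\[
\mu_0\partial_x-\partial_y=2i(\im\mu_0)\,\partial_{\bar\zeta}.
\]
Since $g$ is continuous, it is the Cauchy transform of $\partial_{\bar\zeta}g$. The Cauchy transform of a compactly supported function which is $\mathscr C^\alpha$ on each of two complementary closed half-planes is $\mathscr C^{1,\alpha}$ on each of them \cite[Chapter I]{Vekua}. Therefore, with a universal exponent $m_1$,
\[
\|g\|_{\mathscr C^{1,\alpha}}\le C\lambda^{-m_1}\|\mu_0g_x-g_y\|_{\mathscr C^\alpha}.
\]

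We also have $\|(\mu-\mu_0)g_x\|_{\mathscr C^\alpha}\le Cr\|g\|_{\mathscr C^{1,\alpha}}+C\|g\|_{\mathscr C^1}$. Take $r$ to be a small multiple of $\lambda^{m_1}$, so that the first term can be absorbed. A partition of unity at this scale gives
\[
\|v\|_{\mathscr C^{1,\alpha}}\le C\lambda^{-m_2}(K+\|v\|_{\mathscr C^1}).
\]
Now use $\|v\|_{\mathscr C^1}\le C\|v\|_{\mathscr C^{1,\alpha}}^{\theta}\|v\|_2^{1-\theta}$, valid for some $\theta\in(0,1)$, and \eqref{eq:L2}. We get $\|v\|_{\mathscr C^{1,\alpha}}\le C\lambda^{-m_0}K$.

This estimate holds uniformly along the segment joining $\mu$ to the constant $i$. For the constant $i$, Fourier series give a solution in $H^1$ of the torus. It differs locally from a Cauchy transform by a holomorphic function, so it belongs to $\mathcal V$. Surjectivity of $\Lambda$ follows by the method of continuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:correction}]
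Let $(\dot\delta,\dot P)$ be a tangent vector at $u_0=(\delta,P)$. Put $\dot\varphi=y\dot\delta$ and
\[
v=\dot P\varphi_x-P_x\dot\varphi,\qquad w=\dot P\varphi_y-P_y\dot\varphi .
\]
Direct computation gives
\begin{equation}\label{eq:linearized}
\dot\J=w_x-v_y,\qquad\dot Q=-\frac1{2\pi}\iint_\Sigma w,\qquad w=\mu v+\frac{y\,\J(u_0)}{\varphi_x}\,\dot\delta .
\end{equation}
For the second identity, integrate $yP_y$ by parts and use $p_++p_-=2h\cos\delta$.

Differentiate the boundary conditions $P(x,\pm1)=\langle z(x),e(x\pm\delta)\rangle$, where the scalar product is extended bilinearly, and use $z'=\rho e'$. The linearized boundary conditions then take the form
\[
v(x,1)=v(x,-1)=-\rho\sin\delta\cdot\dot\delta .
\]
So $(\dot\delta,\dot P)\mapsto v$ is an isomorphism onto $\mathcal V$, with inverse
\[
\dot\delta=-\frac{v(\cdot,1)}{\rho\sin\delta},\qquad\dot P=\frac{v+yP_x\dot\delta}{\varphi_x}.
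\]
Since $|\sin\delta|\ge\im\delta\ge\lambda$, the norm of this inverse is at most $C\lambda^{-3}$.

By \eqref{eq:linearized}, $D\G(u_0)$ is the composition of this isomorphism with $\Lambda$, up to a constant factor in the second component and an operator of norm at most $C\eta$. By Lemma \ref{lem:linear}, we may choose $m$ and $\lambda_0$ so that $\|D\G(u_0)^{-1}\|\le\lambda^{-m}$ whenever $\eta\le\lambda^{4m}$.

The second derivative of $\G$ is bounded on the unit ball about $u_0$. For small $\lambda_0$, the map
\[
u\longmapsto u-D\G(u_0)^{-1}\big(\G(u)-(0,Q_0)\big)
\]
is thus a contraction of ratio $1/2$ of the ball of radius $\lambda^{2m}$ about $u_0$, and $D\G$ is invertible on this ball. The fixed point satisfies $\|u-u_0\|\le C\lambda^{-m}\eta\le\eta^{2/3}$.
\end{proof}

\section{Asymptotics of the flux function}\label{app:infinity}

This appendix proves Proposition \ref{prop:infinity}. Problem \eqref{eq:obstacle} does not depend on the origin, which we choose so that
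\[
\Phi(\xi)=\kappa\xi+a_1\xi^{-1}+a_2\xi^{-2}+\cdots .
\]
The origin is then an average of boundary points, so $h>0$. We write $\langle\cdot\rangle$ for the mean over $|\xi|=1$.

\subsection{A variational formula}
Identify the half-cylinder with $\{|\zeta|\ge1\}$ by $\zeta=e^{y+ix}$. With $H(\zeta)=\max_{z\in\Omega}\re(\bar z\zeta)=|\zeta|h(\arg\zeta)$, we have
\[
U=\tfrac12H(\zeta)\,(1-|\zeta|^{-2}).
\]
The function $w=U+\tau-W$ is subharmonic and satisfies $w\le U+\tau$. It vanishes on $|\zeta|=1$, where $w_y$ has mean $\gamma$.

Let $s>0$. Let $b$ be holomorphic in the unit disk and continuous on its closure, with $b(0)=0$. On $e^{-s}\le|\xi|\le1$, put
\begin{equation}\label{eq:test}
f(\xi)=e^s\xi\exp\Big(b(\xi)-\overline{b(e^{-2s}/\bar\xi)}\Big).
\end{equation}
Then $f$ maps the inner circle onto the unit circle with degree one. Assume that $|f|>1$ on the outer circle, and hence inside the ring. The mean of $w\circ f$ over $|\xi|=e^{r-s}$ is a convex function of $r\in[0,s]$. At $r=0$ it vanishes and has derivative $\gamma$. Hence $\gamma s\le\langle w\circ f\rangle$, and
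\begin{equation}\label{eq:variational}
\tau\ge\gamma s-\langle U\circ f\rangle .
\end{equation}

Now let $f$ be the conformal map from a round ring onto $\{0<y<d(x)\}$, preserving the order of the boundary circles. By reflection it has the form \eqref{eq:test}, after a rotation of $\xi$. For this map, equality holds in \eqref{eq:variational}, because $w$ is harmonic in the image and $W=0$ on its outer boundary.

For this map we also have $\min d\le s\le\max d$. By Proposition \ref{prop:obstacle}(1), the oscillation of $d$ is bounded and $2\pi\gamma=\int\rho\cosh d$. Since $\tau\le\gamma s$, we see that $\gamma\to\infty$ as $\tau\to\infty$, and that
\begin{equation}\label{eq:size}
d=\log\gamma+O(1),\qquad s=\log\gamma+O(1).
\end{equation}

\subsection{The lower bound}
Let $V(\xi)=\xi/\overline{\Phi'(1/\bar\xi)}$ for $|\xi|\le1$. It is holomorphic and smooth up to the boundary, $V/\xi$ has no zeros, and $V=\kappa^{-1}\xi+O(\xi^3)$. On the unit circle, $V=\xi\Phi'/|\Phi'|^2$ is an outer normal to $\Omega$ at $\Phi(\xi)$. So $H(V)=\re(\bar\Phi V)$ there, and
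\begin{equation}\label{eq:means}
\langle H(V)\rangle=1,\qquad\Big\langle\frac{H(V)}{|V|^2}\Big\rangle=\re\langle\bar\Phi\,\xi\Phi'\rangle=\frac A\pi .
\end{equation}

Use \eqref{eq:test} with $e^s=2\gamma/\kappa$ and $b=\log(\kappa V/\xi)$. Since $b=O(\xi^2)$, we have $f=2\gamma V(1+O(\gamma^{-4}))$ on the unit circle. By \eqref{eq:variational} and \eqref{eq:means},
\begin{equation}\label{eq:lower}
\tau\ge\gamma\log\frac{2\gamma}\kappa-\gamma+\frac A{4\pi\gamma}-O(\gamma^{-3}).
\end{equation}

\subsection{The upper bound}
Now let $f$ be the conformal map, and write $b=\sum_{k\ge1}b_k\xi^k$. By \eqref{eq:size}, $\log|f|-s$ is bounded on the unit circle. Its Fourier coefficients are $\frac12b_k(1-e^{-2ks})$, so the $b_k$ are uniformly bounded. Put $G=e^s\xi e^{b}$, which is holomorphic in the disk. On the unit circle, $|f|$ and $|G|$ are comparable to $\gamma$, and
\[
f=G\,\big(1-\bar b_1e^{-2s}\xi^{-1}+O(\gamma^{-4})\big).
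\]
Since $\bar\Phi=\kappa\xi^{-1}+\bar a_1\xi+\cdots$ there, we obtain
\[
\re\langle\bar\Phi f\rangle=\kappa e^s-\kappa|b_1|^2e^{-s}+O(\gamma^{-3}).
\]

Put $X=\kappa e^s/2\gamma$ and $B=\langle H(f)-\re(\bar\Phi f)\rangle\ge0$. Equality in \eqref{eq:variational} reads
\begin{equation}\label{eq:upper}
\begin{split}
\tau={}&\gamma\log\frac{2\gamma}\kappa-\gamma-\gamma(X-1-\log X)-\frac B2\\
&+\frac\kappa2|b_1|^2e^{-s}+\frac12\Big\langle\frac{H(f)}{|f|^2}\Big\rangle+O(\gamma^{-3}).
\end{split}
\end{equation}
The second line is $O(\gamma^{-1})$. Comparison with \eqref{eq:lower} gives $X=1+O(\gamma^{-1})$ and $B=O(\gamma^{-1})$.

For $|x-x_0|\le\pi$, we have
\[
h(x)-\langle z(x_0),e(x)\rangle=\int_{x_0}^x\rho(t)\sin(x-t)\,dt\ge(\min\rho)\big(1-\cos(x-x_0)\big).
\]
Taking $x=\arg f$ and $x_0=\arg V$, we get
\[
|\im(f/V)|^2\le C|f|\,\big(H(f)-\re(\bar\Phi f)\big).
\]
So the imaginary part of $f/(2\gamma V)$ has $L^2$ norm $O(\gamma^{-1})$ on the unit circle. The same holds for
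\[
\frac G{2\gamma V}=X\,(1+b_1\xi+\cdots).
\]
This function is holomorphic in the disk, so Parseval's identity shows that it is $1+O(\gamma^{-1})$ in $L^2$. Hence $b_1=O(\gamma^{-1})$, and $f/2\gamma=V+O(\gamma^{-1})$ in $L^2$.

The function $H(\zeta)/|\zeta|^2$ is homogeneous of degree $-1$ and Lipschitz on compact rings. By \eqref{eq:means}, the second line of \eqref{eq:upper} is therefore $A/(4\pi\gamma)+O(\gamma^{-2})$. Dropping the two nonpositive terms in the first line gives the upper bound which matches \eqref{eq:lower}. \qed

\section{An inequality for perimeter, area and capacity}\label{app:ovals}

Write $\Phi'=\kappa g^2$, with $g=1+\sum_{k\ge2}g_k\xi^{-k}$. There is no term in $\xi^{-1}$, because $\Phi'$ has none. For $f=\sum_{k\ge2}f_k\xi^{-k}$, put $\|f\|^2=\sum|f_k|^2$ and $\|f\|_*^2=\sum|f_k|^2/(k-1)$. Parseval's identity and the area formula give
\[
\sigma:=\frac\ell{2\pi\kappa}-1=\|g-1\|^2,\qquad 1-\frac A{\pi\kappa^2}=\|g^2-1\|_*^2 .
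\]

For the map $\Phi_a(\xi)=\xi+8a\xi/(\xi^2+a)$, we have
\[
\kappa=1,\qquad g=\frac{\xi^2-3a}{\xi^2+a},\qquad g_{2n}=4(-a)^n,\qquad\sigma=\frac{16a^2}{1-a^2}.
\]
With $w=\xi^{-2}$,
\[
1+\frac{\xi\Phi_a''}{\Phi_a'}=1+\frac{12aw}{1-3aw}+\frac{4aw}{1+aw}.
\]
For $0\le a<1/3$, the real part of this function is smallest on the unit circle at $w=-1$, where it has the sign of $1-14a-3a^2$. So for $0\le a<a_*$, the curve $\Phi_a(\{|\xi|=1\})$ has positive curvature and turns once. It bounds a table $\mathcal O_a$ with exterior map $\Phi_a$, and $\sigma<0.08$.

\begin{proposition}\label{prop:ovals}
Every table with $\sigma<1/3$ satisfies
\[
\frac A{\pi\kappa^2}\ge1-4\sigma-\frac{\sigma^2}2 .
\]
Equality holds if and only if the table is similar to $\mathcal O_a$, where $16a^2/(1-a^2)=\sigma$.
\end{proposition}

\begin{proof}
Split $g-1=u+v$ into its even and odd parts, and put $X=\|u\|^2$ and $Y=\|v\|^2$, so that $X+Y=\sigma$. The even part of $g^2-1$ is $2u+u^2+v^2$, and its odd part is $2v+2uv$.

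By the Cauchy--Schwarz inequality, with weight $1$ on the first term and weight $2$ on the other $n-1$ terms,
\[
\Big|2g_{2n}+\sum_{i+j=n}g_{2i}g_{2j}\Big|^2\le(2n-1)\Big(4|g_{2n}|^2+\frac12\sum_{i+j=n}|g_{2i}g_{2j}|^2\Big).
\]
Hence $\|2u+u^2\|_*^2\le4X+X^2/2$. Equality holds exactly when $g_{2i}g_{2j}=4g_{2(i+j)}$ for all $i,j\ge1$.

The $k$-th coefficient of $v^2$ is a sum of at most $(k-1)/2$ terms, and so is that of $v+uv$. Therefore
\[
\|v^2\|_*^2\le Y^2/2,\qquad\|2v+2uv\|_*^2\le2Y(1+X).
\]
The triangle inequality for the even part now gives
\begin{align*}
\|g^2-1\|_*^2&\le4X+\frac{X^2}2+Y\sqrt{8X+X^2}+\frac{Y^2}2+2Y(1+X)\\
&=4\sigma+\frac{\sigma^2}2-Y\Big(2-X-\sqrt{8X+X^2}\Big).
\end{align*}
The last bracket is positive for $X<1/3$. This proves the inequality.

Equality holds exactly when $Y=0$ and $g_{2n}=4(g_2/4)^n$ for all $n$. After a rotation, we may assume that $g_2=-4a\le0$. Then $\Phi$ equals $\kappa\Phi_a$ up to a translation.
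\end{proof}

\end{document}
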